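\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\mur}{MU_{\mathbb R}}
\newcommand{\mug}[1]{MU^{(\!(#1)\!)}}
\newcommand{\bH}{\mathbf H}
\newcommand{\bbH}{\bar{\mathbf H}}
\newcommand{\HZ}{H\underline{\Z}}
\newcommand{\piu}{\pi^{u}}

\title{On the length of the differentials on the Kervaire classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $j\ge 7$ we prove that the class $h_j^2$ supports an Adams differential of length at most $j^4 2^{j/2}$, which is roughly the square root of its dimension. This extends the vanishing of the Kervaire invariant from framed manifolds to smooth manifolds whose connectivity is of the same order. Whether the length is bounded independently of $j$ remains open.
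\end{abstract}

\maketitle

\section{Introduction}

Browder \cite{Browder} reduced the Kervaire invariant problem for framed manifolds to the fate of the classes
\[
h_j^2\in\Ext_{\mathcal A}^{2,2^{j+1}}(\F_2,\F_2)
\]
in the Adams spectral sequence. That fate is now known. The classes survive for $j\le 6$, the last two cases being due to Barratt--Jones--Mahowald \cite{BJM} and Lin--Wang--Xu \cite{LWX}. Hill, Hopkins and Ravenel \cite{HHR} proved that they do not survive for $j\ge 7$.

For $j\ge7$ there is thus a unique integer $r_j$ with $d_{r_j}(h_j^2)\ne0$. The proof in \cite{HHR} passes through the Adams--Novikov spectral sequence and says nothing about this integer; see May \cite{May} for a recent discussion. Burklund and Xu \cite{BX} showed that $r_j\ge5$. The only upper bounds we know of come from vanishing lines, and are linear in the dimension $2^{j+1}-2$. Adams' line \cite{AdamsPer}, for example, gives $r_j<2^j$. Because of $v_2$-periodic families, no vanishing line for the sphere can give a sublinear bound (compare \cite{BHSInertia}).

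Our main result is the following.

\begin{thm}\label{main}
For $j\ge7$ the class $h_j^2$ supports a non-zero Adams differential of length
\[
r_j\le j^4\,2^{j/2}.
\]
If $j$ is three times a power of $2$, then $r_j\le 3j^4\,2^{j/3}$.
\end{thm}

Both bounds come from a family of estimates, one for each cyclic $2$-group of order at least $16$.

\begin{thm}\label{family}
Let $k\ge4$ and $n=2^{k-1}$. If $j\ge n+k$, then
\[
r_j\le 2^{j-n+2}+17(k+1)\,n^3\,2^{n/2}.
\]
\end{thm}

This is smaller than the bound from Adams' line as soon as $j\ge 20$.

A bound on $r_j$ allows one to weaken the hypothesis that a manifold be framed. Sufficiently connected manifolds of dimension $2^{j+1}-2$ carry a preferred Wu orientation (\S\ref{sec:manifolds}), and so have a Kervaire invariant in the sense of Browder and Brown \cite{Browder,Brown}.

\begin{thm}\label{geometric}
Let $W$ be a closed smooth manifold of dimension $2^{j+1}-2$, with $j\ge7$. Suppose that $W$ is $\kappa$-connected, or just that its stable normal bundle is trivialized over the $\kappa$-skeleton, for some $\kappa\ge 3j^4 2^{j/2}$. Then $W$ bounds as a Wu-oriented manifold. In particular its Kervaire invariant is zero.
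\end{thm}

\subsection{Outline of the argument}\label{sec:outline}

Until \S\ref{sec:manifolds} all spectra are localized at $2$. Fix $k$, $n$ and $j$ as in Theorem~\ref{family}, let $G$ be cyclic of order $2^k=2n$ with generator $\gamma$, and put
\[
d=2^{j+1}-2,\qquad a_0=2^{j-n+2},\qquad \ell=8(k+1)n^2,\qquad e=n\,2^{n/2+1}.
\]
We write $[Y,X]^G_i$ for $[S^i\wedge Y,X]^G$.

Let $H=H\F_2$, let $\bar H$ be the fiber of its unit, and let $T_a$ be the cofiber of the map from the smash power $\bar H^{a}$ to $S^0$. Define $\bbH$ and $\mathbf T_a$ in the same way from the $G$-spectrum $\bH=H\underline{\F}_2$ of the constant Mackey functor. Giving $T_a$ the trivial action, we have compatible maps $T_a\to\mathbf T_a$.

Two $G$-spaces play a role. The first is the $2$-skeleton $Z$ of the simplicial model of $EG$. The second is the unit sphere
\[
K=S(2^{n/2+2}V),\qquad V=\operatorname{ind}_{C_4}^G\sigma,
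\]
where $\sigma$ is the sign representation. It has dimension $e-1$, and all of its isotropy groups are $C_2$. Since $S(V)$ is $2$-connected, we may fix a $G$-map $Z\to S(V)\subset K$.

We construct a connective $G$-spectrum $M$ with a unit $S^0\to M$, and a localization $D^{-1}M$, for which three theorems hold.

\begin{thm}[The Gap Theorem]\label{gap}
The restriction map
\[
[K_+,D^{-1}M]_d^G\to[Z_+,D^{-1}M]_d^G
\]
is zero.
\end{thm}

\begin{thm}[The Lifting Theorem]\label{lifting}
Let $Y$ be a finite $G$-CW complex whose isotropy groups are contained in $C_2$, and suppose $\dim Y<p\le e$. For $a\ge a_0$ and $i\le d$ the map
\[
[Y_+,\bbH^{a+p\ell}\wedge M]_i^G\to[Y_+,\bbH^{a}\wedge M]_i^G
\]
is zero.
\end{thm}

\begin{thm}[The Detection Theorem]\label{detection}
Let $a\ge a_0+\ell$, and suppose that $d_r(h_j^2)=0$ for all $r\le a$. Then there are elements
\[
\theta\in\pi_dT_a\qquad\text{and}\qquad\theta'\in[Z_+,M]^G_d
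\]
which have the same image in $[Z_+,T_a\wedge M]^G_d$, and such that the image of $\theta'$ in $[Z_+,D^{-1}M]^G_d$ is non-zero.
\end{thm}

To deduce Theorem~\ref{family}, put $a_1=a_0+3\ell$ and $a=a_1+e\ell$. Suppose that $r_j>a$, and choose $\theta$ and $\theta'$ as in the Detection Theorem. The image of $\theta$ in $[K_+,\mathbf T_a\wedge M]_d^G$ has a boundary in $[K_+,\bbH^a\wedge M]^G_{d-1}$. By the Lifting Theorem this boundary goes to zero in $[K_+,\bbH^{a_1}\wedge M]^G_{d-1}$. The image of $\theta$ in $[K_+,\mathbf T_{a_1}\wedge M]_d^G$ therefore comes from some $\theta''\in[K_+,M]^G_d$.

The difference $\theta''|_Z-\theta'$ now comes from $[Z_+,\bbH^{a_1}\wedge M]^G_d$, and so is zero by the Lifting Theorem with $p=3$. By the Gap Theorem $\theta'$ maps to zero in $[Z_+,D^{-1}M]_d^G$. This is a contradiction. Hence
\[
r_j\le a_0+(e+3)\ell\le 2^{j-n+2}+17(k+1)n^32^{n/2}.
\]

For $7\le j\le21$, the first assertion of Theorem~\ref{main} follows from \cite{HHR} and $r_j<2^j$. For $j\ge22$, take the largest $k$ with $n+k\le j$. Then $(j-k)/2\le n\le j-k$, and Theorem~\ref{family} gives
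\[
r_j\le\big(4\cdot2^{k/2}+17(k+1)2^{-k/2}n^3\big)2^{j/2}\le 22\,n^3\,2^{j/2}\le j^42^{j/2}.
\]
For the second assertion take $n=2j/3$.

\subsection{Relation to other work}

The scheme of gap, periodicity and detection is that of \cite{HHR}, and detection on a cyclic group goes back to Ravenel \cite{Rav78}. We rely on the equivariant theorems of \cite{HHR} throughout. They cannot be applied directly, because a class which survives only finitely many differentials does not map to the spectrum $\Omega$ of \cite{HHR}. We pass instead to a quotient $M$ which retains the gap, and on which $v_0,\dots,v_{n-1}$ are nilpotent of small order.

Such a class also need not lift to the Adams--Novikov $E_2$-term, so the calculation of the $2$-line used in \cite{HHR} is not available. We replace it by a vanishing theorem for the algebraic Novikov $E_2$-term and a calculation in the infinite group $G\rtimes\Z$.

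Norming up a relation on an Euler class is the method of Duan--Li--Shi \cite{DLS}, and a similar bound is used at the prime $3$ in \cite{OpenAI}. The Lifting Theorem is an explicit form of the genericity of vanishing lines \cite{HPS}. It exploits the equivariant Adams filtration of Real bordism, studied in \cite{HK,LSWX}. The truncations in \S\ref{sec:trunc} are those underlying synthetic spectra \cite{Pst}. The method of \S\ref{sec:manifolds} is due to Stolz \cite{Stolz}; see also \cite{BHS}.

The Uniform Doomsday Conjecture of Burklund and Xu \cite{BX} predicts that $r_j$ is eventually constant. We neither prove nor disprove this, and we do not identify the target of the differential. In Theorem~\ref{family} the first term accounts for the powers of $v_n$ in dimension $d$, and the second for the nilpotence of the Euler class of $V$. No choice of $n$ makes both small.

\subsection{Summary of the contents}

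Section~\ref{sec:recall} lists the results we need from \cite{HHR}. The spectrum $M$ is built in \S\ref{sec:M}. The Gap and Lifting Theorems are proved in \S\ref{sec:gap} and \S\ref{sec:lifting}. Section~\ref{sec:algebra} contains the algebraic vanishing theorem, and \S\ref{sec:detection} the proof of the Detection Theorem. Theorem~\ref{geometric} is proved in \S\ref{sec:manifolds}.

\section{Norms of Real bordism}\label{sec:recall}

We use the notation of \cite{HHR}. Thus $\mug G=N_{C_2}^G\mur$, the symbol $\piu_*$ denotes underlying homotopy, $\rho_C$ is the regular representation of $C$, and $a_U$ is the Euler class of a representation $U$. The sequence $z,\gamma z,\dots,\gamma^{n-1}z$ is written $G\cdot z$. All constructions are derived. An element of degree $2w$ is said to have \emph{weight} $w$.

Let $R$ be the restriction to $G$ of $\mug{C_{4n}}$. It is a $G$-equivariant commutative algebra under $\mug G$.

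\subsection{Generators}\label{sec:generators}

By \cite[\S5]{HHR},
\[
\piu_*\mug G=\Z_{(2)}[G\cdot r_1,G\cdot r_2,\dots],\qquad
\piu_*R=\piu_*\mug G[G\cdot b_1,G\cdot b_2,\dots].
\]
Here $r_i$ and $b_i$ have weight $i$, and $\gamma^n$ acts in weight $i$ by $(-1)^i$. (Until the end of \S\ref{sec:lifting}, $r_i$ denotes this generator and not the length of a differential.) The $r_i$ are the coefficients of the strict isomorphism from the canonical formal group law to the $2$-typification of its conjugate by $\gamma$. One may change $r_i$ by decomposables. If $i+1$ is not a power of $2$, one may replace $r_i$ by any polynomial generator of $\pi_*MU$ of weight $i$. For a non-trivial subgroup $C\subset G$ we write $r_i^C$ for the corresponding elements coming from $\mug C$.

For $X$ equal to $\mur$, $\mug G$ or $R$, restriction is an isomorphism $\pi^{C_2}_{i\rho_2}X\to\piu_{2i}X$ (\cite{HK}, \cite[\S5.2]{HHR}). We write $\bar z$ for the lift of $z$.

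A sequence $z_1,z_2,\dots$ in $\piu_*R$ determines a map of associative algebras
\[
B=S^0[G\cdot\bar z_1,G\cdot\bar z_2,\dots]\to R,
\]
and a quotient $R$-module $R\wedge_BS^0$ \cite[\S2.4]{HHR}. The restriction of this quotient to $C_2$ is the smash product over $R$ of the cofibers $R/\gamma^l\bar z_i$, $0\le l<n$.

\subsection{Slices}\label{sec:slices}

By a \emph{cell} of dimension $m|C|$ we mean a spectrum $G_+\wedge_CS^{m\rho_C}$ with $m\in\Z$ and $C$ non-trivial. The algebra $B$ is a wedge of cells. A \emph{refinement} of $R$ is a map $\widehat W\to R$ from a wedge of cells whose underlying spheres give a basis of $\piu_*R$. We use the following facts \cite[\S\S4.6, 6, 8]{HHR}.

\begin{enumerate}
\item The odd slices of $R$ vanish, and a refinement $\widehat W\to R$ identifies the wedge of its slices with $\HZ\wedge\widehat W$.
\item If $\widehat S$ is a cell, then $\pi_i^G(\HZ\wedge\widehat S)=0$ for $-4<i<0$.
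\item If $z_1,z_2,\dots$ are polynomial generators of $\pi_*MU$, then the $\mur$-module $\mur/(\bar z_1,\bar z_2,\dots)$ is $\HZ$.
\end{enumerate}

\subsection{Periodicity}\label{sec:periodicity}

For $1\ne C\subset G$ put $\bar{\mathfrak d}^C_i=N_{C_2}^C\bar r^C_{2^i-1}$, and let
\[
D=\prod_{1\ne C\subset G}N_C^G\,\bar{\mathfrak d}^C_{|G/C|}\in\pi^G_{*\rho_G}\mug G.
\]
The Periodicity and Homotopy Fixed Point Theorems \cite[\S\S9.2, 10]{HHR} say that for every $D^{-1}\mug G$-module $X$,
\begin{equation}\label{period}
\pi_i^GX\cong\pi^G_{i+2^{n+k+1}}X.
\end{equation}

We also need the relation
\begin{equation}\label{euler}
a_\sigma^{2^i}\,a_{\rho_4-1}^{2^i-1}\,\bar{\mathfrak d}_i^{C_4}=0\in\pi_\star^{C_4}\mug{C_4}.
\end{equation}
Indeed, by the Slice Differentials Theorem \cite[\S9.1]{HHR} the representative of this class is the target of the differential on $u_{2\sigma}^{2^{i-1}}$. It lies on the vanishing line of the slice spectral sequence, so there is nothing in higher filtration.

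\subsection{Formal groups}\label{sec:formal}

An action of a group $\Gamma$ on a homogeneous formal group law over a graded ring $A_*$, by strict isomorphisms, gives a map of cosimplicial rings
\begin{equation}\label{cochains}
\pi_*MU^{\wedge\bullet+1}\to C^\bullet(\Gamma;A_*)
\end{equation}
to the group cochains. If $\Gamma=G$ and $C_2$ acts by the conjugation action, then the action is classified by an equivariant ring map $\piu_*\mug G\to A_*$. See \cite[\S11.3]{HHR}.

\section{The spectrum $M$}\label{sec:M}

\subsection{The Lubin--Tate point}

Let $A=\Z_2[\zeta]$, with $\zeta$ a primitive root of unity of order $2n$, and let $\varpi=\zeta-1$. Let $F$ be a $2$-typical model of the Lubin--Tate formal $A$-module over $A$ \cite{LT}. Let $\gamma$ act on $F$ by $[\zeta]$. Making $F$ homogeneous gives a strict action of $G$ over $A_*=A[u^{\pm1}]$, where $u$ has weight $1$ and $\gamma u=\zeta u$. This is classified by an equivariant map
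\[
\phi:\piu_*\mug G\to A_*.
\]

Write $\pi_*MU=\Z_{(2)}[v_1,v_2,\dots][x_m]$. Here the $v_i$ are the Hazewinkel generators, $m+1$ runs through the numbers which are not powers of $2$, and the $x_m$ are chosen to vanish on $2$-typical formal group laws. Put $v_0=2$.

\begin{lem}\label{point}
The elements $\phi(r_1)$ and $\phi(D)$ are units. One has $\phi(x_m)=0$ for all $m$, and $\phi(v_i)\in\varpi A_*$ for $i<n$.
\end{lem}

\begin{proof}
This is the calculation made for $C_8$ in \cite[\S11.4]{HHR}. If $c\in A$ has valuation $i$, then modulo $\varpi$ the series $[c](x)$ begins with $x^{2^i}$. Since $2$ has valuation $n$, the reduction of $F$ has height $n$.

If $C$ has index $i$ and its generator acts by $[\zeta']$, then $\zeta'-1$ has valuation $i$. So $[\zeta'](x)\equiv x+x^{2^i}+\cdots$ modulo $\varpi$. Since $F$ is $2$-typical, $\phi(r^C_{2^i-1})$ is, modulo $\varpi$, the coefficient of $x^{2^i}$ in the homogeneous form of this series or of its inverse. It is therefore a unit. The class underlying $D$ is a product of conjugates of these elements.
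\end{proof}

\subsection{The quotient}

For $m\ge2$ we choose new generators $s_m$ of weight $m$, with
\[
\phi(s_m)\equiv0\pmod{2^{k+1}}.
\]
If $m+1$ is not a power of $2$, take $s_m=x_m$. Otherwise subtract from $r_m$ a suitable $\Z_{(2)}$-linear combination of the elements $r_1^{m-1}\gamma^lr_1$. This is possible because their images span the weight $m$ part of $A_*$ over $\Z_2$. We have
\[
\piu_*\mug G=\Z_{(2)}[G\cdot r_1,G\cdot s_2,G\cdot s_3,\dots].
\]

Extend $\phi$ equivariantly to $\piu_*R$ by $\phi(b_1)=\phi(r_1)$ and $\phi(b_i)=0$ for $i>1$. Put
\[
y=r_1^{2n}+\beta,\qquad\beta=\prod_{l=0}^{n-1}\gamma^lb_1^2.
\]
The element $\beta$ is invariant under $G$. Since $\zeta^{n(n-1)}=-1$, we have $\phi(y)=0$. Define
\[
B=S^0[G\cdot\bar y,G\cdot\bar s_2,G\cdot\bar s_3,\dots],\qquad M'=R\wedge_BS^0,\qquad M=M'/2^{k+1}.
\]

Because $\gamma^ly=(\gamma^lr_1)^{2n}+\beta$, the ring $\piu_*R$ is a free module over the polynomial ring $\Z_{(2)}[G\cdot y,G\cdot s_2,\dots]$. A basis is given by the products
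\begin{equation}\label{basis}
\prod_{l=0}^{n-1}(\gamma^lr_1)^{c_l}\cdot(\text{a monomial in the }\gamma^lb_i),\qquad0\le c_l<2n.
\end{equation}
So $\piu_*M$ is the quotient of $\piu_*R$ by the regular sequence
\begin{equation}\label{sequence}
2^{k+1},\ G\cdot y,\ G\cdot s_2,\ G\cdot s_3,\ \dots.
\end{equation}
It is concentrated in even degrees, and $\phi$ induces an equivariant map
\begin{equation}\label{evaluate}
\piu_*D^{-1}M\to A_*/2^{k+1}.
\end{equation}

\begin{lem}\label{nilpotent}
Let $\mathfrak b\subset\piu_*R$ be the ideal generated by the squares of the elements \eqref{sequence}, and let $c=8(k+1)n$. Then $v_i^c\in\mathfrak b$ for $0\le i<n$.
\end{lem}

\begin{proof}
The quotient of $\piu_*\mug G$ by the ideal $(2,\ \gamma^lr_1-r_1,\ \gamma^ls_m)$ is $\F_2[r_1]$, which $\phi$ embeds in $A_*/\varpi$. By Lemma~\ref{point}, $v_i$ lies in this ideal. Modulo $2$ we have $(\gamma^lr_1-r_1)^{4n}\equiv(\gamma^ly)^2+y^2$, and raising to the power $4n$ is additive. So $v_i^{4n}\in(2)+\mathfrak b$. Now raise to the power $2(k+1)$.
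\end{proof}

\section{The Gap Theorem}\label{sec:gap}

\begin{lem}\label{pure}
The spectrum $M'$ has a decreasing filtration whose terms have connectivity tending to infinity, and whose layers are wedges of spectra $\HZ\wedge\widehat S$, with $\widehat S$ a cell.
\end{lem}

\begin{proof}
The basis \eqref{basis} is realized by a map to $R$ from the wedge of cells
\[
\widehat W=N_{C_2}^G\Big(\bigvee_{0\le c<2n}S^{c\rho_2}\Big)\wedge S^0[G\cdot\bar b_1,G\cdot\bar b_2,\dots].
\]
So $\widehat W\wedge B\to R$ is both a refinement and a map of right $B$-modules.

We use the regular slice filtration \cite{Ullman,HY}. It agrees on $R$ with the slice filtration of \cite{HHR}, by \S\ref{sec:slices}(1). The smash product of spectra which are $\ge t$ and $\ge t'$ in this filtration is $\ge t+t'$. Hence the covers $P_\bullet X$ form a lax monoidal functor from $G$-spectra to filtered $G$-spectra.

Filter $B$ by letting $B_t$ be the wedge of its cells of dimension at least $t$. Since $B_t\ge t$, the map $B\to R$ lifts to a map of filtered algebras $B_\bullet\to P_\bullet R$. Then
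\[
P_\bullet R\wedge_{B_\bullet}S^0
\]
is a filtration of $M'$ whose $t$-th term is $\ge t$. Its associated graded spectrum is $(\gr R)\wedge_BS^0$. Multiplication in the graded algebra $\gr R$ gives a map of right $B$-modules
\[
\HZ\wedge\widehat W\wedge B\to\gr R,
\]
which is an equivalence by \S\ref{sec:slices}(1). Therefore $(\gr R)\wedge_BS^0\simeq\HZ\wedge\widehat W$.
\end{proof}

\begin{lem}\label{vanish}
The group $\pi_d^GD^{-1}M$ is zero.
\end{lem}

\begin{proof}
Smashing with $S^{-m\rho_G}$ takes cells to cells. By Lemma~\ref{pure} and \S\ref{sec:slices}(2), the groups $\pi^G_{-2}$ and $\pi^G_{-3}$ of $S^{-m\rho_G}\wedge M'$ vanish for all $m$. The same is then true of $D^{-1}M'$, and so $\pi^G_{-2}D^{-1}M=0$. Since $j\ge n+k$, the result follows from \eqref{period}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}]
Put $m=2^{n/2+2}$. Write $\rho_4-1=\sigma+\lambda$, where $\lambda$ is the faithful plane representation of $C_4$. The squaring map $S^\lambda\to S^{2\sigma}$ shows that $a_\lambda$ divides $a_\sigma^2$. So \eqref{euler}, with $i=n/2$, gives
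\[
a_\sigma^{m-1}\,\bar{\mathfrak d}^{C_4}_{n/2}=0.
\]
Apply $N_{C_4}^G$. The norm of $a_\sigma$ is $a_V$, and the norm of $\bar{\mathfrak d}^{C_4}_{n/2}$ divides $D$. Hence $a_V^{m-1}$ annihilates $\pi^G_\star D^{-1}M$.

Now compare the cofibration sequences
\[
S(V)_+\to S^0\to S^V\qquad\text{and}\qquad S(mV)_+\to S^0\to S^{mV}.
\]
For $z\in[K_+,D^{-1}M]^G_d$, the boundary of $z|_{S(V)}$ is $a_V^{m-1}$ times the boundary of $z$, and so is zero. Thus $z|_{S(V)}$ comes from $\pi_d^GD^{-1}M$, which vanishes by Lemma~\ref{vanish}.
\end{proof}

\section{The Lifting Theorem}\label{sec:lifting}

Until the last paragraph of this section we work with $C_2$-spectra, and $C$ denotes either subgroup of $C_2$. Write $E=\mur$, and put
\[
E'=E/(2,\bar v_1,\dots,\bar v_{n-1},\ \text{all }\bar x_m),\qquad E''=E/(\bar v_n,\bar v_{n+1},\dots).
\]
By \S\ref{sec:slices}(3), $E'\wedge_EE''\simeq\bH$.

\begin{lem}\label{staircase}
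Let $X=E'\wedge_EX'$, with $X'$ a connective $E$-module. If $i<(a+1)(2^n-1)$, then the map
\[
\pi_i^C(\bbH^{a+1}\wedge X)\to\pi_i^C(\bbH^a\wedge X)
\]
is zero.
\end{lem}

\begin{proof}
Let $U$ be the fiber of $E\to E''$. Put $X_0=X$ and $X_{q+1}=U\wedge_EX_q$. This tower has three properties.

First, $X_q$ is $q(2^n-1)$-connective. This is because $U$ is built from modules $S^{m\rho_2+l}\wedge E$ with $m\ge2^n-1$ and $l\ge0$.

Second, the cofiber $E''\wedge_EX_q$ of $X_{q+1}\to X_q$ is an $\bH$-module, since it has $E'\wedge_EE''$ as a smash factor.

Third, $\bH\wedge X_{q+1}\to\bH\wedge X_q$ is null. To see this, recall that $\bH\wedge E$ is a wedge of spectra $\bH\wedge S^{m\rho_2}$, so that $\pi^{C_2}_{m\rho_2}(\bH\wedge E)=H_{2m}(MU;\F_2)$. Every $\bar v_i$ thus has zero Hurewicz image. It follows that $\bH\wedge E\to\bH\wedge E''$ has an $E$-module retraction, and so $\bH\wedge U\to\bH\wedge E$ is a null map of $E$-modules.

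Write $\Pi(p,q)=\pi^C_i(\bbH^p\wedge X_q)$. Let $\alpha$ denote the maps which lower $p$ by one, and $\alpha'$ the maps which lower $q$ by one. By the second property, the image of $\alpha$ in $\Pi(p,q)$ is contained in the image of $\alpha'$. The kernel of $\alpha$ on $\Pi(p+1,q+1)$ is the image of $\pi^C_{i+1}(\bH\wedge\bbH^p\wedge X_{q+1})$. By the third property it is contained in the kernel of $\alpha'$.

Given $z_0\in\Pi(a+1,0)$, we may therefore choose $z_q\in\Pi(a+1-q,q)$, for $q\le a+1$, with $\alpha z_q=\alpha'z_{q+1}$. By the first property $z_{a+1}=0$. If $\alpha'z_{q+1}=0$, then $\alpha z_q=0$, and hence $\alpha'z_q=0$ when $q>0$. Downward induction gives $\alpha z_0=0$.
\end{proof}

\begin{lem}\label{block}
For $a\ge a_0$ and $i<d+e$, the map
\[
\pi_i^C(\bbH^{a+\ell}\wedge M)\to\pi_i^C(\bbH^a\wedge M)
\]
is zero.
\end{lem}

\begin{proof}
As a $C_2$-spectrum, $M$ is the smash product over $R$ of the cofibers $R/\bar z$, with $z$ running through \eqref{sequence}. Multiplication by $\bar z^2$ is a null $R$-module map on $R/\bar z$, hence on $M$. By Lemma~\ref{nilpotent}, so is multiplication by $\bar v_l^c$ for $l<n$. Therefore $M$ is a retract of
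\[
X=E/(2^c,\bar v_1^c,\dots,\bar v_{n-1}^c)\wedge_EM.
\]

Filter each $E/\bar v_l^c$ by the powers of $\bar v_l$, and give $X$ the total filtration. It has at most $nc=\ell$ layers. Each is a wedge of spectra
\[
S^{m\rho_2}\wedge E/(2,\bar v_1,\dots,\bar v_{n-1})\wedge_EM,\qquad m\ge0.
\]
Since all the $x_m$ occur in \eqref{sequence}, each layer has the form considered in Lemma~\ref{staircase}. That lemma applies in our range, because
\[
d+e\le3\cdot2^j\le a_0(2^n-1).
\]

If an element of $\pi_i^C(\bbH^{a+1}\wedge X)$ comes from some term of the filtration, its image in $\pi_i^C(\bbH^a\wedge X)$ thus comes from the next smaller term. After $\ell$ steps it is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lifting}]
Suppose that an element of $[Y_+,\bbH^{a+\ell}\wedge M]^G_i$ vanishes on the $(q-1)$-skeleton of $Y$. Its restriction to the $q$-skeleton comes from a sum of groups $\pi^C_{i+q}(\bbH^{a+\ell}\wedge M)$, with $C\subset C_2$. By Lemma~\ref{block}, its image in $[Y_+,\bbH^a\wedge M]_i^G$ vanishes on the $q$-skeleton. Apply this for $q=0,\dots,p-1$.
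\end{proof}

\section{A gap in the algebraic Novikov $E_2$-term}\label{sec:algebra}

Let $I=(v_0,v_1,\dots)\subset BP_*$. Recall from \cite{Miller} or \cite[\S4.4]{RavGreen} that
\[
BP_*BP/I=\mathcal P=\F_2[\xi_1,\xi_2,\dots],\qquad\gr_IBP_*=Q=\F_2[q_0,q_1,\dots],
\]
and that the coaction is
\[
q_m\mapsto\sum_iq_i\otimes\xi_{m-i}^{2^i},\qquad\xi_0=1.
\]
Both $q_i$ and $\xi_i$ have weight $2^i-1$. Graded by weight, $\mathcal P$ is the dual Steenrod algebra. Put $\bar Q=Q/q_0$. We write $H^s(Q)_{f,w}$ for the part of $\Ext^s_{\mathcal P}(\F_2,Q)$ of degree $f$ in the $q_i$ and of weight $w$, and similarly for $\bar Q$. Let $\nu$ be the $2$-adic valuation on the integers.

\begin{prop}\label{algebra}
If $3\le f\le2^{J-5}$, then $H^2(\bar Q)_{f,2^J}=0$.
\end{prop}

The proof lowers the cohomological degree by alternating two steps. The first is an analogue of the use of Adams operations to bound torsion.

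\begin{lem}\label{torsion}
If $w\ne0$, then $q_0^{2^{\nu(w)+1}}$ annihilates $H^*(Q)_{*,w}$.
\end{lem}

\begin{proof}
Regard $\operatorname{Spec}Q$ as the scheme of additive power series $q(x)=\sum q_ix^{2^i}$. The group scheme of invertible additive power series $h$ acts on it by
\[
q\cdot h=h'(0)^{-1}\,q\circ h,
\]
and $q_0$ is invariant. The group $H^*(Q)_{*,w}$ is $\Ext^*(Q,Q(w))$ in the category of equivariant $Q$-modules, where $Q(w)$ is the twist of $Q$ by the character $h'(0)^w$.

Write $\nu=\nu(w)$, extend scalars to $\F_2[\epsilon]/(\epsilon^{2^\nu+1})$, and put $\mu=1+q_0^2\epsilon$. The series $p(x)=q_0^{-2}q(q_0x)$ has coefficients in $Q$ and linear term $x$. So
\[
z_q(x)=x+q_0\,p^{-1}(\epsilon\,q(x))
\]
is an additive series over $Q[\epsilon]/(\epsilon^{2^\nu+1})$, with $z_q'(0)=\mu$. After inverting $q_0$ it is $q^{-1}\circ(\mu q)$. Since $q_0$ is not a zero divisor, it follows that
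\[
q\cdot z_q=q\qquad\text{and}\qquad z_{q\cdot h}=h^{-1}\circ z_q\circ h.
\]

Thus $z$ is a natural automorphism of all equivariant modules, and so commutes with every $\Ext$ class. It acts trivially on $Q$, and by $\mu^{\pm w}$ on $Q(w)$. Therefore $\mu^w-1=q_0^{2^{\nu+1}}\epsilon^{2^\nu}$ annihilates $H^*(Q)_{*,w}\otimes\F_2[\epsilon]/(\epsilon^{2^\nu+1})$.
\end{proof}

\begin{lem}\label{steps}
\begin{enumerate}
\item If $w\ne0$, then $H^0(Q)_{f,w}=0$.
\item If $s\ge1$, $w\ne0$ and $H^s(Q)_{f,w}\ne0$, then $H^{s-1}(\bar Q)_{f',w}\ne0$ for some $f'$ with $f<f'\le f+2^{\nu(w)+1}$.
\item If $H^s(\bar Q)_{f,w}\ne0$, then there are integers $0\le p\le s$, $c_1,\dots,c_p\ge1$ and $w'$ such that
\[
H^{s-p}(Q)_{f,w'}\ne0\qquad\text{and}\qquad w=2w'+f+\sum_{l=1}^p(2^{c_l}-1).
\]
\item If $H^1(Q)_{f,w}\ne0$, then $w$ is a power of $2$ or $w\le3f$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from Lemma~\ref{torsion}. For (2), put $m=2^{\nu(w)+1}$. By the same lemma the connecting homomorphism
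\[
H^{s-1}(Q/q_0^m)_{f+m,w}\to H^s(Q)_{f,w}
\]
is onto. Now filter $Q/q_0^m$ by the powers of $q_0$.

For (3), let $\mathcal P'=\F_2[\xi_1^2,\xi_2^2,\dots]$, and let $\mathcal E$ be the exterior quotient of $\mathcal P$ by the $\xi_i^2$. The coaction on $\bar Q$ factors through $\mathcal P'$, so there is a Cartan--Eilenberg spectral sequence
\[
H^{s-p}(\mathcal P';H^p(\mathcal E)\otimes\bar Q)\Longrightarrow H^s(\bar Q).
\]
The algebra $H^*(\mathcal E)$ is polynomial on classes of cohomological degree $1$ and weights $2^c-1$, $c\ge1$. Filter it by weight, so that the layers are trivial comodules. Finally, $\xi_i\mapsto\xi_i^2$, $q_i\mapsto q_{i+1}$ is an isomorphism from $(\mathcal P,Q)$ to $(\mathcal P',\bar Q)$. In degree $f$ it takes weight $w'$ to weight $2w'+f$.

For (4) we may assume $w\ne0$. The first three parts give $w=f'\le f+2^{\nu(w)+1}$. If $w$ is not a power of $2$, then $2^{\nu(w)+1}\le2w/3$.
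\end{proof}

\begin{proof}[Proof of Proposition~\ref{algebra}]
We use the following observation. If $2^J$ exceeds a power of $2$, it does so by at least $2^{J-1}$. If it exceeds a sum of two powers of $2$, it does so by at least $2^{J-2}$.

Suppose that $H^2(\bar Q)_{f,2^J}\ne0$, and apply Lemma~\ref{steps}(3).

If $p=2$, then $w'=0$ and $2^J=2^{c_1}+2^{c_2}+(f-2)$. This contradicts the observation.

If $p=1$, then $2^J=2w'+2^{c_1}+(f-1)$ with $H^1(Q)_{f,w'}\ne0$. By the observation $w'$ is not a power of $2$, so $w'\le3f$. Then $0<2^J-2^{c_1}<7f$, which is again impossible.

If $p=0$, then $2^J=2w'+f$ with $H^2(Q)_{f,w'}\ne0$. Here $2^{\nu(w')+1}=2^{\nu(f)}\le f$. By part (2) we have $H^1(\bar Q)_{f',w'}\ne0$ for some $f<f'\le2f$. Apply part (3) again. There are two possibilities.

The first is $w'=f'+2^c-1$. Then $2^J-2^{c+1}=f+2f'-2$ lies between $1$ and $5f$, which is impossible.

The second is $w'=2w''+f'$ with $H^1(Q)_{f',w''}\ne0$. Then $2^J-4w''=f+2f'$ lies between $1$ and $5f$, so $w''$ is not a power of $2$. Hence $w''\le3f'\le6f$ and $2^J\le29f$, contrary to hypothesis.
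\end{proof}

\section{The Detection Theorem}\label{sec:detection}

Write $\Lambda^\bullet=\pi_*MU^{\wedge\bullet+1}$, and use $I$ also for the ideal generated by the $v_i$ in $\Lambda^\bullet$ or in $\piu_*R$. The Hopf algebroids of $MU$ and $BP$ are equivalent at $2$, so
\[
H^*(I^f\Lambda/I^{f+1}\Lambda)=H^*(Q)_{f,*}.
\]
Put
\[
w=2^j,\qquad N=2^{j-n+1}+n(k+1).
\]
Our hypotheses on $j$ and $k$ give $N\le2^{j-5}$ and $N\le a_0+\ell$.

A product of $N$ of the $v_i$ which has weight at most $w$ has at most $w/(2^n-1)$ factors with $i\ge n$. It therefore has at least $n(k+1)$ factors with $i<n$. Since $(\varpi^n)=(2)$, Lemma~\ref{point} shows that
\begin{equation}\label{small}
\text{$\phi$ takes such a product into $2^{k+1}A_*$.}
\end{equation}
So \eqref{cochains} induces a map
\begin{equation}\label{algmap}
H^2(\Lambda/I^N)_w\to H^2(G;A_w/2^{k+1}),
\end{equation}
in which the subscript denotes the weight.

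\subsection{The algebraic statement}

\begin{prop}\label{algdetect}
If $z\in H^2(\Lambda/I^N)_w$ is non-zero in $H^2(\Lambda/I)_w$, then its image under \eqref{algmap} is non-zero.
\end{prop}

\begin{proof}
We first enlarge the group. Let $\breve A=W(\bar\F_2)[\zeta]$, and let $\iota$ be its $W(\bar\F_2)$-linear automorphism sending $\zeta$ to $\zeta^{-1}$. The formal group $\iota F$, with $c\in A$ acting by $\iota([\iota c])$, is again a Lubin--Tate module. Any two such modules are isomorphic over $\breve A$ \cite[Lemma 2]{LT}. A choice of isomorphism $\psi$, together with $\iota$, gives an automorphism $\tau$ of the pair $(\breve A,F)$ with $\tau\gamma\tau^{-1}=\gamma^{-1}$. So the action of $G$ extends to a strict action of
\[
\Gamma=G\rtimes\langle\tau\rangle,\qquad\langle\tau\rangle\cong\Z,
\]
over $\breve A_*=\breve A[u^{\pm1}]$.

Modulo $\varpi$, the map $\iota$ is the identity, and $\psi$ conjugates $[\zeta]$ into $[\zeta^{-1}]$. Both of these series begin $x+x^2$, so $\psi'(0)\equiv1$. Thus $\Gamma$ acts trivially on $\breve A_*/\varpi=\bar\F_2[u^{\pm1}]$.

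By \eqref{small}, $z$ determines a class $z_\Gamma\in H^2(\Gamma;\breve A_w/2^{k+1})$. Let $\bar z_\Gamma\in H^2(\Gamma;\bar\F_2)$ be its reduction modulo $\varpi$. We claim that $\bar z_\Gamma\ne0$.

Let $t_1\in\Lambda^1$ be the coefficient of $x^2$ in the universal strict isomorphism. Then $\chi=t_1^{w/2}$ is a cocycle in $\bar\Lambda=\Lambda/2$. By Adams' calculation of the $2$-line \cite{AdamsHopf}, $\chi\cup\chi$ represents the only non-zero element of $H^2(\Lambda/I)_w$. So the class $z-\chi\cup\chi$ in $H^2(\bar\Lambda/I^N)_w$ comes from $H^2(I\bar\Lambda/I^N\bar\Lambda)_w$.

The fourth power map is an endomorphism of the cosimplicial ring $\bar\Lambda$. It takes this last group into
\[
H^2(I^4\bar\Lambda/I^{4N}\bar\Lambda)_{4w}.
\]
This group is zero by Proposition~\ref{algebra}, since $4N\le2^{(j+2)-5}$. The ideal $I^{4N}$ maps to zero in $\bar\F_2[u^{\pm1}]$ in weight $4w$, by the count which gave \eqref{small}. Moreover the fourth power map is bijective on $C^\bullet(\Gamma;\bar\F_2)$. It follows that $\bar z_\Gamma$ is the cup square of the image of $\chi$.

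That image is a homomorphism $\Gamma\to\bar\F_2$ which is non-zero on $\gamma$. The abelianization of $\Gamma$ is $\Z/2\times\Z$. Let $X,Y\in H^1(\Gamma;\F_2)$ be dual to $\gamma$ and $\tau$. The image of $\chi$ is $cX+c'Y$ with $c\ne0$. We have $Y^2=0$, while $X^2\ne0$ because $X$ does not lift to $\Z/4$. So $\bar z_\Gamma=c^2X^2\ne0$, as claimed.

Now suppose that $z_\Gamma$ restricts to zero on $G$. Since $2n$ divides $w$, the group $G$ acts trivially on $\breve A_w$. By the Hochschild--Serre sequence, $z_\Gamma$ comes from
\[
H^1\big(\langle\tau\rangle;\operatorname{Hom}(G,\breve A_w/2^{k+1})\big).
\]
Every homomorphism from $G$ to $\breve A_w/2^{k+1}$ takes values in the multiples of $2$, and so vanishes modulo $\varpi$. By naturality $\bar z_\Gamma=0$, a contradiction. Since $z_\Gamma|_G$ comes from the image of $z$ under \eqref{algmap}, the result follows.
\end{proof}

\subsection{Truncations of the Adams resolution}\label{sec:trunc}

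For a spectrum $X$ put
\[
L_tX=\Tot\,\tau_{<t}(H^{\wedge\bullet+1}\wedge X).
\]
This is a functor which preserves finite products, and there is a natural map $X\to L_tX$. The $E_2$-term of the spectral sequence of this totalization is the part of the Adams $E_2$-term of $X$ in internal degrees less than $t$. It has finitely many non-zero filtrations in each stem. We need four properties.

\begin{enumerate}
\item Suppose $d_r(h_j^2)=0$ for $r\le a$, and let $t=d+a+2$. Then $h_j^2$ is a permanent cycle in the spectral sequence for $L_tS^0$. It is represented by an element $\theta_L\in\pi_dL_tS^0$ whose image in $\pi_dL_{d+3}S^0$ is non-zero.

\item If $X$ is a smash power of $MU$, its Adams spectral sequence is concentrated in even stems, and its Adams filtration is the $I$-adic one. So $\pi_iL_tX=\pi_iX/I^{t-i}$ for $i<t$, and the higher groups vanish.

\item The map $L_tS^0\to\Tot L_t(MU^{\wedge\bullet+1})$ is an equivalence. Indeed each $H^{\wedge q+1}$ is an $MU$-module, so its $MU$-resolution is split. Its totalization is therefore preserved by $\tau_{<t}$.

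\item There are natural maps
\[
L_tX\to\Tot_{a-1}\tau_{<t}(H^{\wedge\bullet+1}\wedge X)\leftarrow T_a\wedge X
\]
under $X$, and the fiber of the second is $(t-a+1)$-connective.
\end{enumerate}

For $t=d+a+2$ this fiber is $(d+3)$-connective, so the second map in (4) is an isomorphism on $\pi_d$. If $G$ acts on $X$, it is also an isomorphism on $[Z_+,-]^G_d$. On these groups we thus get natural maps from $L_tX$ to $T_a\wedge X$.

\subsection{Proof of Theorem~\ref{detection}}

Put $t=d+a+2$. Choose $\theta_L$ as in (1), and let $\theta\in\pi_dT_a$ be its image under (4).

Consider $\theta_L$ as an element of $\pi_d\Tot L_t(MU^{\wedge\bullet+1})$. By (2) and Lemma~\ref{steps}(1), the cosimplicial group $\pi_dL_t(MU^{\wedge\bullet+1})$ has no $H^0$. The odd homotopy groups vanish. So $\theta_L$ restricts to zero in $\Tot_1$, and its restriction to $\Tot_2$ comes from a normalized cocycle
\[
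z\in(\Lambda^2/I^a)_w.
\]
If $z$ were a coboundary modulo $I$, the image of $\theta_L$ in $\pi_d\Tot_2L_{d+3}(MU^{\wedge\bullet+1})$ would be zero. The spectra $L_{d+3}(MU^{\wedge p})$ have no homotopy above degree $d+2$, so its image in $\pi_d\Tot$ would be zero as well. This contradicts (1) and (3). Since $a\ge N$, Proposition~\ref{algdetect} applies to $z$.

The map of commutative algebras from $MU$ to the spectrum underlying $R$ extends canonically to a map of cosimplicial commutative algebras
\[
MU^{\wedge\bullet+1}\to C^\bullet(G;R).
\]
On homotopy groups, its composite with $\phi$ is \eqref{cochains}. Apply $L_t$, and recall that $\pi_d\Tot_2C^\bullet(G;X)=[Z_+,X]^G_d$. Collapsing the $1$-skeleton of $Z$ gives a natural map from the normalized cochains,
\[
\partial:C^2(G;\piu_{d+2}X)\to[Z_+,X]_d^G.
\]
When $\piu_{d+1}X=0$, its kernel is the group of coboundaries. By naturality the image of $\theta_L$ in $[Z_+,L_tR]^G_d$ is $\partial z_R$, where $z_R\in C^2(G;\piu_{d+2}R/I^a)$ is the image of $z$.

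Lift $z_R$ to a normalized cochain $\tilde z$ with values in $\piu_{d+2}R$. Then $\partial\tilde z\in[Z_+,R]_d^G$ and $\theta_L$ have the same image in $[Z_+,L_tR]^G_d$. By (4), $\partial\tilde z$ and $\theta$ have the same image in $[Z_+,T_a\wedge R]^G_d$. Let $\theta'\in[Z_+,M]^G_d$ be the image of $\partial\tilde z$.

It remains to check that $\theta'$ is non-zero in $[Z_+,D^{-1}M]^G_d$. By \eqref{small}, the cochain $\phi\tilde z$ represents the image of $z$ under \eqref{algmap}. It is therefore not a coboundary. By \eqref{evaluate}, neither is the image of $\tilde z$ in $C^2(G;\piu_{d+2}D^{-1}M)$. Since $\piu_{d+1}D^{-1}M=0$, this completes the proof. \qed

\section{Highly connected manifolds}\label{sec:manifolds}

In this section $j\ge7$ is arbitrary, $d=2^{j+1}-2$ and $q=d/2$.

\subsection{Wu orientations}

Let $BO\langle v\rangle$ be the fiber of the Wu class
\[
BO\to K'=K(\Z/2,q+1),
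\]
and let $MO\langle v\rangle$ be its Thom spectrum. A lift of the stable normal bundle to $BO\langle v\rangle$ is a \emph{Wu orientation}. The generalized Kervaire invariant of a Wu-oriented $d$-manifold depends only on its class in $\pi_dMO\langle v\rangle$, and is zero on the zero class \cite{Browder,Brown}. The following fact is part of Browder's analysis. We include a proof.

\begin{lem}\label{wu}
The group $\pi_dMO\langle v\rangle$ is $2$-primary, and its elements of Adams filtration at least $3$ are zero.
\end{lem}

\begin{proof}
Use the Eilenberg--Moore cosimplicial model $BO\times(K')^\bullet$ of $BO\langle v\rangle$, regarded as an object over $BO$. Fiberwise it is the cosimplicial model of $\Omega K'$. The $\Tot$ tower of its suspension spectrum converges \cite{Bousfield}, and has $sq$-connective layers $\Sigma^{-s}(K')^{\wedge s}$.

Passing to Thom spectra gives a map
\[
MO\langle v\rangle\to\Tot_2\big(MO\wedge(K')^\bullet_+\big)
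\]
with $3q$-connective fiber. It is injective on $\pi_d$. Its target is built from the three $H$-modules $MO\wedge\Sigma^{-s}(K')^{\wedge s}$, $s=0,1,2$.
\end{proof}

Let $BO_0=BO$, $BO_1=BSO$, $BO_2=BSpin,\dots$ be the distinct connective covers of $BO$, with Thom spectra $MO_i$. The bottom homotopy group of $BO_i$ lies in degree at most $2i+2$. By Stong \cite{Stong}, the mod $2$ cohomology of $BO_i$ in degrees less than $2^i$ comes from its bottom Eilenberg--Mac~Lane space. Hence for $i\ge j+1$,
\begin{equation}\label{stong}
\tilde H_*(BO_{i+1};\F_2)\to\tilde H_*(BO_i;\F_2)\quad\text{is zero for }*\le d+1.
\end{equation}

In particular $BO_{j+2}$ lifts to $BO\langle v\rangle$, and any two lifts agree on $BO_{j+3}$. This gives the preferred Wu orientation of a $BO_{j+3}$-manifold. On a framed manifold it is the one determined by the framing.

\subsection{Proof of Theorem~\ref{geometric}}

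Put $a=r_j+3$. By Theorem~\ref{main} we have $\kappa\ge2(j+3+a)+1$. So $W$ defines a class in $\pi_dMO_{j+3+a}$. Let $\omega\in\pi_dMO_{j+3}$ be its image. By Lemma~\ref{wu} we may localize at $2$, and it suffices to show that $\omega$ has Adams filtration at least $3$.

Give the spectra $MO_i/S^0$ minimal cell structures. By \eqref{stong} and the Thom isomorphism, each of the maps
\[
MO_{i+1}/S^0\to MO_i/S^0,\qquad j+3\le i<j+3+a,
\]
restricts to a map of $d$-skeleta which is zero in mod $2$ homology. So the image of $\omega$ in $\pi_d(MO_{j+3}/S^0)$ has Adams filtration at least $a$. The image of $\omega$ in $\pi_d(T_a\wedge MO_{j+3})$ therefore comes from an element $\theta\in\pi_dT_a$.

The only non-zero element of the Adams $E_2$-term of the sphere in stem $d$ and filtration at most $2$ is $h_j^2$ \cite{AdamsHopf}. If $\theta$ had non-zero image in $\pi_dT_3$, it would thus be represented by $h_j^2$. We would then have $d_r(h_j^2)=0$ for all $r\le a-3=r_j$, which is false. So $\theta$ maps to zero in $\pi_dT_3$, and $\omega$ maps to zero in $\pi_d(T_3\wedge MO_{j+3})$. \qed

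\begin{thebibliography}{99}

\bibitem{AdamsHopf} J.~F. Adams, \emph{On the non-existence of elements of Hopf invariant one}, Ann. of Math. \textbf{72} (1960), 20--104.

\bibitem{AdamsPer} J.~F. Adams, \emph{A periodicity theorem in homological algebra}, Proc. Cambridge Philos. Soc. \textbf{62} (1966), 365--377.

\bibitem{BJM} M.~G. Barratt, J.~D.~S. Jones and M.~E. Mahowald, \emph{Relations amongst Toda brackets and the Kervaire invariant in dimension 62}, J. London Math. Soc. \textbf{30} (1984), 533--550.

\bibitem{Bousfield} A.~K. Bousfield, \emph{On the homology spectral sequence of a cosimplicial space}, Amer. J. Math. \textbf{109} (1987), 361--394.

\bibitem{Browder} W. Browder, \emph{The Kervaire invariant of framed manifolds and its generalization}, Ann. of Math. \textbf{90} (1969), 157--186.

\bibitem{Brown} E.~H. Brown, Jr., \emph{Generalizations of the Kervaire invariant}, Ann. of Math. \textbf{95} (1972), 368--383.

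\bibitem{BHS} R. Burklund, J. Hahn and A. Senger, \emph{On the boundaries of highly connected, almost closed manifolds}, arXiv:1910.14116.

\bibitem{BHSInertia} R. Burklund, J. Hahn and A. Senger, \emph{Inertia groups in the metastable range}, arXiv:2010.09869.

\bibitem{BX} R. Burklund and Z. Xu, \emph{The Adams differentials on the classes $h_j^3$}, arXiv:2302.11869.

\bibitem{DLS} Z. Duan, G. Li and X.~D. Shi, \emph{Vanishing lines in chromatic homotopy theory}, arXiv:2204.08600.

\bibitem{HHR} M.~A. Hill, M.~J. Hopkins and D.~C. Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Ann. of Math. \textbf{184} (2016), 1--262; arXiv:0908.3724.

\bibitem{HY} M.~A. Hill and C. Yarnall, \emph{A new formulation of the equivariant slice filtration with applications to $C_p$-slices}, Proc. Amer. Math. Soc. \textbf{146} (2018), 3605--3614.

\bibitem{HPS} M.~J. Hopkins, J.~H. Palmieri and J.~H. Smith, \emph{Vanishing lines in generalized Adams spectral sequences are generic}, Geom. Topol. \textbf{3} (1999), 155--165.

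\bibitem{HK} P. Hu and I. Kriz, \emph{Real-oriented homotopy theory and an analogue of the Adams--Novikov spectral sequence}, Topology \textbf{40} (2001), 317--399.

\bibitem{LSWX} G. Li, X.~D. Shi, G. Wang and Z. Xu, \emph{Hurewicz images of Real bordism theory and Real Johnson--Wilson theories}, arXiv:1707.03438.

\bibitem{LWX} W. Lin, G. Wang and Z. Xu, \emph{On the last Kervaire invariant problem}, arXiv:2412.10879.

\bibitem{LT} J. Lubin and J. Tate, \emph{Formal complex multiplication in local fields}, Ann. of Math. \textbf{81} (1965), 380--387.

\bibitem{May} J.~P. May, \emph{A brief note on the Hopf and Kervaire invariant one problems}, arXiv:2609.18942.

\bibitem{Miller} H.~R. Miller, \emph{On relations between Adams spectral sequences, with an application to the stable homotopy of a Moore space}, J. Pure Appl. Algebra \textbf{20} (1981), 287--312.

\bibitem{OpenAI} OpenAI, \emph{The Kervaire invariant problem at the prime three}, preprint, 2026, github.com/openai/math.

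\bibitem{Pst} P. Pstr\k{a}gowski, \emph{Synthetic spectra and the cellular motivic category}, Invent. Math. \textbf{232} (2023), 553--681.

\bibitem{Rav78} D.~C. Ravenel, \emph{The non-existence of odd primary Arf invariant elements in stable homotopy}, Math. Proc. Cambridge Philos. Soc. \textbf{83} (1978), 429--443.

\bibitem{RavGreen} D.~C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, 2nd ed., AMS Chelsea, 2004.

\bibitem{Stolz} S. Stolz, \emph{Hochzusammenh\"angende Mannigfaltigkeiten und ihre R\"ander}, Lecture Notes in Math. 1116, Springer, 1985.

\bibitem{Stong} R.~E. Stong, \emph{Determination of $H^*(BO(k,\dots,\infty),Z_2)$ and $H^*(BU(k,\dots,\infty),Z_2)$}, Trans. Amer. Math. Soc. \textbf{107} (1963), 526--544.

\bibitem{Ullman} J. Ullman, \emph{On the slice spectral sequence}, Algebr. Geom. Topol. \textbf{13} (2013), 1743--1755.

\end{thebibliography}

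\end{document}
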